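\documentclass{amsart}

\usepackage{amsmath,amssymb,enumerate}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\id}{\mathrm{Id}}

\newtheorem{thm}{Theorem}
\newtheorem{lma}{Lemma}
\newtheorem{qun}{Question}

\title{The Arnold conjecture above H\"older exponent one third}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that a Hamiltonian homeomorphism of the $2n$-torus, or of any closed nonpositively curved K\"ahler manifold of real dimension $2n$, has at least $2n+1$ fixed points if it and its inverse are H\"older with exponent greater than $1/3$. The corresponding intersection theorem holds in the cotangent bundle of any closed manifold. The action is controlled by attaching a Lagrange multiplier to each dyadic interval of time.
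\end{abstract}
\maketitle

\section{Introduction}
This note is about the amount of regularity on which symplectic fixed point theorems depend. Let $(M,\omega)$ be a closed connected symplectic manifold. A \emph{Hamiltonian homeomorphism} of $M$ is a homeomorphism which is a uniform limit of Hamiltonian diffeomorphisms. For $\alpha,\beta\in(0,1)$ we call a homeomorphism $\phi$ \emph{$(\alpha,\beta)$-H\"older} if, locally,
\begin{itemize}
\item $d(\phi(x),\phi(y))\leq Cd(x,y)^{\alpha}$,
\item $d(\phi^{-1}(x),\phi^{-1}(y))\leq Cd(x,y)^{\beta}$.
\end{itemize}

Arnold conjectured that a Hamiltonian diffeomorphism has at least as many fixed points as a function on $M$ must have critical points. Conley and Zehnder \cite{CZ} proved this for tori. Rudyak and Oprea \cite{RO}, building on work of Floer and Hofer, proved it when $\omega$ and $c_1$ vanish on $\pi_2(M)$. In these cases the number in question is $\dim M+1$. Some hypothesis on $M$ is needed, see \cite{Jiao}.

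On surfaces the conjecture remains true for Hamiltonian homeomorphisms, by a theorem of Matsumoto \cite{Mat}. In dimension four and above, Buhovsky, Humili\`ere and Seyfaddini \cite{BHS1} constructed on every $M$ a Hamiltonian homeomorphism with only one fixed point, which is even smooth away from that point. They later showed that, on symplectically aspherical manifolds, the fixed point set is infinite if there are too few distinct spectral invariants \cite{BHS2}. This gives no lower bound on the number of fixed points, since one point can carry many spectral invariants. Their work leaves the following open.
\begin{qun}
Which moduli of continuity force a Hamiltonian homeomorphism to satisfy the Arnold conjecture?
\end{qun}
The difference between the actions of two fixed points is the area between an arc joining them and its image. Young's integral \cite{Young} defines this area when the H\"older exponent exceeds $1/2$, and it is not available for smaller exponents. Nevertheless we prove:
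\begin{thm}\label{fixed}
Let $M$ be a closed connected K\"ahler manifold of nonpositive sectional curvature, for example a torus with a constant symplectic form. Let $\phi$ be an $(\alpha,\beta)$-H\"older Hamiltonian homeomorphism of $M$, where
\begin{equation}\label{exps}
\frac{\alpha}{1-\alpha}+\frac{\beta}{1-\beta}>1.
\end{equation}
Then $\phi$ has at least $\dim M+1$ fixed points. In particular this holds if $\alpha=\beta>1/3$.
\end{thm}
We deduce this from a result on Lagrangian intersections. Let $N$ be a closed connected manifold, identified with the zero section of $T^*N$, and fix a field $\kk$. Write $\cl(N)$ for the largest length of a nonzero cup product of classes of positive degree, with coefficients in arbitrary local systems of $\kk$-vector spaces.
\begin{thm}\label{lag}
Let $\phi:\Omega\to\Omega'$ be a homeomorphism between open subsets of $T^*N$, with $N\subset\Omega$. Suppose that there are compactly supported Hamiltonian diffeomorphisms $f_j$ of $T^*N$ such that $f_j\to\phi$ on $\Omega$ and $f_j^{-1}\to\phi^{-1}$ on $\Omega'$, locally uniformly. If $\phi$ is $(\alpha,\beta)$-H\"older and \eqref{exps} holds, then $N\cap\phi(N)$ has at least $\cl(N)+1$ points.
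\end{thm}
The cup-length estimate for smooth maps is due to Hofer \cite{Hof} and Laudenbach and Sikorav \cite{LS}. Without the H\"older condition the intersection can be a single point \cite{BHS3}. The substitutes proved in \cite{BHS3} and \cite{AI2} again involve the number of spectral invariants.

The proof shows that a local version of the action varies by at most a positive power of $r$ on a ball of radius $r$. No such estimate is possible when $\alpha=\beta=1/3$. To see this, let $h$ equal $1$ near $0$ and vanish on $[1,\infty)$, and consider the time-one map of the Hamiltonian $h(|z|^2/r^2)$. It and its inverse move points by at most $2r$ and have Lipschitz constant $O(r^{-2})$, so they are $1/3$-H\"older uniformly as $r\to0$. Yet the fixed points near the origin and those outside the ball of radius $r$ have actions differing by $1$.

We make no claim about the number of fixed points when \eqref{exps} fails. The curvature assumption in Theorem \ref{fixed} serves to move the problem into a cotangent bundle, where sheaf theory is available, and we do not treat general symplectically aspherical manifolds.

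\section{Proof}
We will show that one intersection point can account for only one min-max value. The main step is Lemma \ref{dyadic}. It lets us use the H\"older continuity of a Hamiltonian, which comes from $\phi$, together with the H\"older continuity of its trajectories, which comes from $\phi^{-1}$.

\subsection{Sheaves}
We use Tamarkin's category \cite{Tam,GS}, whose objects play the part of generating functions. Let $X$ be a manifold and consider the derived category of sheaves of $\kk$-vector spaces on $X\times\RR$, with coordinates $(q,t)$. Write $\star$ for tensor product along $X$ combined with convolution, with compact supports, in $t$. For a smooth function $b$ on $X$ put $e_b=\kk_{\{t\geq b(q)\}}$. Then $\mT(X)$ is the full subcategory of objects $F$ for which the natural map $e_0\star F\to F$ is an isomorphism. For such $F$, the object $e_b\star F$ is the image of $F$ under $(q,t)\mapsto(q,t+b(q))$. For a constant $c\geq0$ the restriction $e_0\to e_c$ induces $\tau_c:F\to e_c\star F$.

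We regard $F\in\mT(X\times Y)$ as a family $F_y\in\mT(X)$, and write $\int_YF$ for its direct image with compact supports. Pullbacks along projections are left out of the notation. By base change and the projection formula, these integrals obey Fubini's rule, commute with restriction, and commute with convolution by objects independent of the variable of integration.

Call $F$ \emph{tame} if every nonzero covector in its microsupport $SS(F)$ has positive $dt$-component, and put
\[\Lambda(F)=\{(q,p,t)\in T^*X\times\RR:\ dt-p\,dq\in SS(F)\}.\]
Thus $\Lambda(e_b)$ is the 1-jet of $b$. In a family, the component of $p$ along a parameter is the \emph{momentum} of that parameter. For $A\in\mT(\pt)$ we call $\Lambda(A)\subset\RR$ the \emph{spectrum}, and write $A^t$ for the cohomology of the stalk at $t$. The morphism $\tau_c$ gives maps $A^{t+c}\to A^t$. Two objects are \emph{$\epsilon$-close} if the morphism $\tau_{2\epsilon}$ of each factors through the translate of the other by $\epsilon$.

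The following facts are standard. See \cite[\S\S5.1--5.4]{KS} and \cite{GS} for the first two, \cite[\S4]{AI1} for the third and \cite[Part 4]{Gui} for the last.
\begin{enumerate}
\item[(S1)] Tameness is preserved by cones, by $e_b\star$, by pullback along smooth maps, and by $\int_Y$ if the projection is proper on the support. The set $\Lambda$ of the result is contained, respectively, in the union of the given sets, in the translate by the 1-jet of $b$, in the pullback, and in the projection of the locus where the $Y$-momentum is zero.
\item[(S2)] A tame family over $\RR$ with zero momentum is constant. A tame object vanishes over any open subset of $X$ above which $\Lambda$ is empty. If $[t,t+c]$ misses the spectrum of $A$ then $A^{t+c}\to A^t$ is an isomorphism.
\item[(S3)] If a tame family $A_s\in\mT(\pt)$ has momentum of size at most $\epsilon$ for $0\leq s\leq1$, then $A_0$ and $A_1$ are $\epsilon'$-close for every $\epsilon'>\epsilon$.
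\item[(S4)] An object of $\mT(\pt)$ with finite spectrum is a direct sum of shifts of \emph{bars} $\kk_{[a,b)}$, where infinite endpoints are allowed.
\end{enumerate}
We also need the quantisation theorem \cite[Theorem 3.7, Remark 3.9, Propositions 3.12 and A.6]{GKS}, see also \cite{GS}.
\begin{thm}[Guillermou, Kashiwara and Schapira]\label{gks}
Let $H_s$ be a compactly supported Hamiltonian on $T^*X$. There are autoequivalences $\Phi_H^s$ of $\mT(X)$, given by convolution with a kernel followed by integration, with the following properties for tame $F$.
\begin{itemize}
\item $\Phi^s_HF$ is the unique tame family starting at $F$ in which $s$ has momentum $-H_s(q,p)$.
\item $\Lambda(\Phi_H^sF)$ is the image of $\Lambda(F)$ under the flow
\[\dot q=\partial_pH,\qquad\dot p=-\partial_qH,\qquad\dot t=\langle p,\dot q\rangle-H.\]
\item If $H$ depends smoothly on $u\in\RR^d$, with support locally uniformly compact, then $\Phi^1_HF$ is a tame family. The momentum of $u$ is $-\int_0^1\partial_uH_s\,ds$, evaluated along the trajectory.
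\end{itemize}
\end{thm}
For a Hamiltonian diffeomorphism $f$ we choose a generating Hamiltonian and write $\Phi_f$ for its time-one functor. By uniqueness, $\Phi_f^{-1}\Phi_H^s\Phi_fF\cong\Phi^s_{H\circ f}F$. For the same reason $\Phi_H^s$ commutes with restriction to an open set $U\subset X$ if $H$ is compactly supported in $T^*U$.

\subsection{Essential levels}
We say that $t$ is an \emph{$\eta$-essential level} of $A\in\mT(\pt)$ if $A^{t+\eta}\to A^t$ is nonzero. It is then $\eta'$-essential for all $0\leq\eta'\leq\eta$. The next lemma is a version of the local-to-global torsion estimates in \cite{GV}.
\begin{lma}\label{ess}
\begin{enumerate}
\item[(a)] If $A$ is an iterated extension of $A_1,\ldots,A_m$ and $t$ is $m\eta$-essential for $A$, then some $A_i$ has an $\eta$-essential level in $[t,t+m\eta]$.
\item[(b)] If $\dim Y=m-1$ and $t$ is $m\eta$-essential for $\int_YF$, then some $F_y$ has an $\eta$-essential level in $[t,t+m\eta]$.
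\item[(c)] If $A\star B$ has a $2\eta$-essential level, then $A$ and $B$ both have $\eta$-essential levels.
\end{enumerate}
\end{lma}
\begin{proof}
In (a) the groups $A^t$ have natural filtrations with $m$ steps, whose graded pieces are subquotients of the $A_i^t$. If the conclusion fails, each map $A^{t+i\eta}\to A^{t+(i-1)\eta}$, $1\leq i\leq m$, is zero on the graded pieces. Their composite is therefore zero.

In (b) use the filtration coming from the spectral sequence $H^i_c(Y;\mathcal{H}^k(F|_{Y\times\{t\}}))$, where $0\leq i\leq m-1$. A morphism which is zero on the cohomology of all stalks is zero on this page, so the same argument applies. Part (c) follows from (b), because $A\star B$ is the integral over $s\in\RR$ of the family $(e_s\star A)\otimes B|_{\{s\}}$.
\end{proof}

\subsection{Dyadic multipliers}
Smoothing a Hamiltonian changes the associated sheaves only slightly, but it may change the trajectories completely. The following lemma retains the information about the original trajectories.
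\begin{lma}\label{dyadic}
Let $G_s$ and $G'_s$, $s\in[0,1]$, be compactly supported Hamiltonians on $T^*\RR^n$ with $|G-G'|\leq\epsilon$ and $|\nabla G'|\leq v$, where $\epsilon>0$. Suppose that, for $1\leq k\leq m$, the displacement of every trajectory of $G$ over every dyadic time interval of length $2^{-k}$ is at most $\ell_k$, where $\ell_k>0$. Let $p,y\in\RR^n$ and $\kappa>0$. Then every $3\epsilon$-essential level $t$ of
\[A=\left(\Phi^1_Ge_{\langle p,\cdot\rangle}\right)_y\star\kk_{[0,\kappa)}\]
satisfies
\[|t-\langle p,y\rangle|\leq\kappa+3\epsilon+\max|G|+2^{-m}v^2+2\sum_{k=1}^m2^k\ell_k^2.\]
\end{lma}
\begin{proof}
Let $I$ range over the dyadic intervals in $[0,1]$ of length $2^{-k}$, $1\leq k\leq m$, and put $\ell_I=\ell_k$. Introduce a parameter $u=(u_I)$ with $u_I\in\RR^{2n}$, and set
\[G^u_s(z)=G_s\Big(z-\sum_{I\ni s}u_I\Big).\]
Replace $G$ by $G^u$ in the definition of $A$, applying Theorem \ref{gks} successively on the $2^m$ shortest intervals. This gives a tame family $F_u\in\mT(\pt)$ with $F_0=A$. Define $F'$ from $G'$ in the same way.

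Each point of $\Lambda(F)$ comes from a trajectory $z(s)=(Q(s),P(s))$ of $G^u$ with $P(0)=p$ and $Q(1)=y$. Its $t$-coordinate is
\begin{equation}\label{action}
\langle p,y\rangle+\int_0^1\langle P-P(0),dQ\rangle-\int_0^1G_s^u\,ds,
\end{equation}
or this number plus $\kappa$. The momentum of $u_I$ is $\mu_I=\int_I\nabla G_s^u\,ds$. By Hamilton's equations,
\begin{equation}\label{momentum}
|\mu_I|=|\Delta_Iz|,
\end{equation}
where $\Delta_I$ denotes the increment over $I$. The same holds for $F'$.

The speed of the trajectories, and hence \eqref{action}, is bounded independently of $u$. Since $\tau_\kappa=0$ on $F$, (S2) shows that $t$ is bounded on the support of $F$. This also applies to $F'$ and to the families obtained by interpolating linearly between $G$ and $G'$. For small $\nu>0$ define
\[g(u)=\sum_I2\ell_I\sqrt{|u_I|^2+\nu^2},\qquad A_\pm=\int_ue_{\pm g}\star F,\qquad A'_\pm=\int_ue_{\pm g}\star F'.\]
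As $g$ is proper, (S1) applies to these integrals. The interpolation parameter has momentum of size at most $\epsilon$, so $A_\pm$ and $A'_\pm$ are $\frac54\epsilon$-close by (S3).

We claim that, for small $\nu$, each $A_\pm$ is $\frac14\epsilon$-close to a shift of $A$ in degree. Consider the family $\int_ue_{\pm g(u)}\star F_{\lambda u}$ with parameter $\lambda\in[0,1]$. By (S1), the momentum of $\lambda$ is of the form $\sum_I\langle\mu_I,u_I\rangle$, where the $\mu_I$ belong to a trajectory of $G^{\lambda u}$ and
\begin{equation}\label{crit}
\lambda\mu_I\pm\frac{2\ell_Iu_I}{\sqrt{|u_I|^2+\nu^2}}=0\quad\mbox{for all }I.
\end{equation}
If $|\mu_I|\leq\sqrt2\,\ell_I$ then \eqref{crit} forces $|u_I|\leq\nu$. We prove both inequalities by induction on the length of $I$. On a shortest interval $z$ is a translate of a trajectory of $G$, so $|\mu_I|\leq\ell_I$ by \eqref{momentum}. Now suppose that $|u_J|\leq\nu$ for all $J\subsetneq I$. The parameters $u_J$ with $J\supseteq I$ contribute a translation which is constant on $I$. After undoing it, $z|_I$ is a trajectory of a vector field within $O(\nu)$ of that of $G$. Gronwall's inequality gives $|\mu_I|\leq\ell_I+O(\nu)$, with a constant depending only on $G$ and $m$. For small $\nu$ this completes the induction.

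Thus $\lambda$ has momentum $O(\nu)$. At $\lambda=1$ the family equals $A_\pm$, and at $\lambda=0$ it equals $A\star\int_ue_{\pm g}$. Since $g$ is convex and proper, $\int_ue_{\pm g}$ is $e_{\pm\min g}$ up to a shift in degree, and $\min g=O(\nu)$. The claim follows from (S3).

Next we bound the spectrum of $A'_\pm$. It comes from trajectories of $(G')^u$ satisfying \eqref{crit} with $\lambda=1$. By \eqref{momentum}, these satisfy $|\Delta_Iz|\leq2\ell_I$ for every $I$. Put $S_I=\int_I\langle P-P(\inf I),dQ\rangle$. If $I'$ and $I''$ are the left and right halves of $I$, then
\[S_I=S_{I'}+S_{I''}+\langle\Delta_{I'}P,\Delta_{I''}Q\rangle.\]
This is the subdivision identity behind Young's integral and the theory of rough paths \cite{Young,Lyons}. On a shortest interval $|S_I|\leq(2^{-m}v)^2$. Summing, we find that the action \eqref{action} for $G'$ differs from $\langle p,y\rangle$ by at most
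\[E=\max|G|+\epsilon+2^{-m}v^2+2\sum_{k=1}^m2^k\ell_k^2.\]
As $g\geq0$, the spectrum of $A'_+$ is bounded below by $\langle p,y\rangle-E$, and that of $A'_-$ is bounded above by $\langle p,y\rangle+E+\kappa$. Both objects have $\tau_\kappa=0$, so by (S2) they vanish beyond these respective bounds.

Finally, up to degree $A$ is $\frac32\epsilon$-close to both $A'_+$ and $A'_-$. If $t$ is $3\epsilon$-essential for $A$, then both have a nonzero stalk at $t+\frac32\epsilon$. This gives the estimate.
\end{proof}

\subsection{Local actions}
We now take the setting of Theorem \ref{lag} and assume that $Z=N\cap\phi(N)$ is finite. Let $n=\dim N$. Choose a closed coordinate ball in $N$ whose interior $U$ contains $Z\cup\phi^{-1}(Z)$, and a metric on $N$ which is Euclidean on $U$. Choose a compact neighbourhood $O\subset\Omega'\cap T^*U$ of $Z$ with $\phi^{-1}(O)\subset T^*U$. For $z\in O$ let $y_z\in U$ be the base point of $\phi^{-1}(z)$. We write $f=f_j$. All radii $r$ are smaller than a fixed small $r_0$, and $C$, $c$ denote positive constants independent of $j$, $r$ and $z\in O$.

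For $z=(q_0,p_0)$ put $\bar z=(q_0,-p_0)$ and $l_z(q)=\langle p_0,q-q_0\rangle$. A \emph{lens at $(z,r)$} is a sheaf
\[W=\kk_{\{b_0\leq t<b_1\}},\]
where $b_0\leq b_1$ are smooth, agree for $|q-q_0|\geq r$, and satisfy
\[|b_i-l_z|\leq r^2,\qquad|db_i-p_0|\leq r\qquad\mbox{for }|q-q_0|\leq2r.\]
It lies in an exact triangle $W\to e_{b_0}\to e_{b_1}$, and $\tau_{2r^2}$ vanishes on it. In particular, (S1) applies to convolution with $W$. We consider the objects
\begin{equation}\label{AB}
A=\int_NW\star\Phi_fe_h,\qquad B=\left(\Phi_f^{-1}W'\right)_y,
\end{equation}
where $W$ is a lens at $(\bar z,r)$, $W'$ is a lens at $(z,r)$, $y\in N$, and $h$ is a smooth function on $N$ equal to a linear function $\langle p,\cdot\rangle$ on $U$.

Fix $\theta>0$, small enough for Lemmas \ref{exist} and \ref{carrier} below. If $a$ is a $\theta r^2$-essential level of some such $A$, we call $a-\langle p,y_z\rangle$ a \emph{forward action} of $f$ at $(z,r)$. If $b$ is a $\theta r^2$-essential level of some such $B$, we call $-b$ a \emph{backward action} at $(z,r)$.

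Fix also an even smooth function $w$, supported in $(-1,1)$, equal to $1/4$ near $0$, nonincreasing on $[0,1]$ and with $|w'|\leq1/2$.
\begin{lma}\label{exist}
If $\theta$ is small, forward and backward actions exist at every $(z,r)$.
\end{lma}
\begin{proof}
Let $\zeta=r^2w(|q-q_0|/r)$ and $V=\kk_{\{0\leq t<\zeta\}}$. Take $W=e_{-l_z}\star V$ and $W'=e_{l_z}\star V$. There is an exact triangle
\[W\star W'\to V\to\kk_{\{\zeta\leq t<2\zeta\}}.\]
We have $\int_NV=\kk_{[0,r^2/4)}[-n]$. For $0\leq t<r^2/4$ the set $\{\zeta\leq t<2\zeta\}$ is the difference of two concentric open balls, so it has no compactly supported cohomology. Hence $\int_NW\star W'$ has an $r^2/5$-essential level.

Choose a smooth injection $\iota:N\to\RR^d$ with $\iota(q)=(q,0)$ on $U$, and put $h_\xi=\langle\xi,\iota\rangle$ for $\xi\in\RR^d$. A closed half-space has no compactly supported cohomology, so
\[\int_\xi e_{h_\xi(q)-h_\xi(y)}=\kk_{\{q=y,\ t\geq0\}}[-d].\]
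This is Fourier inversion, as in \cite{Tam}. Inserting it between $\Phi_f$ and $\Phi_f^{-1}$ gives
\[\int_NW\star W'\cong\int_{(\xi,y)}e_{-h_\xi(y)}\star\Big(\int_NW\star\Phi_fe_{h_\xi}\Big)\star\left(\Phi_f^{-1}W'\right)_y[d].\]
Now apply parts (b) and (c) of Lemma \ref{ess}.
\end{proof}

\begin{lma}\label{compare}
There is $\sigma>0$ with the following property. Given $r$, for all sufficiently large $j$, any forward action at $(z,r)$ and any backward action at $(z',r')$ differ by at most $Cr^\sigma$, provided that $z,z'\in O$, $|z-z'|\leq r$ and $r'\in\{r,2r\}$.
\end{lma}
\begin{proof}
Let $a$ and $b$ be the essential levels in question, belonging to objects $A$ and $B$ as in \eqref{AB}, where $W'$ is now a lens at $(z',r')$. Both objects have nonempty spectrum. By (S1) and the H\"older bound for $\phi^{-1}$, for large $j$ we get $|p|\leq C$ and $|y-y_z|\leq Cr^\beta$. It therefore suffices to bound $|a+b-\langle p,y\rangle|$ by a positive power of $r$. We do this by building $A\star B$ out of objects to which Lemma \ref{dyadic} applies.

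\emph{Step 1: localisation.} Let $F_0=\Phi_fe_h$. Choose an autonomous Hamiltonian $K$ with $|\nabla K|\leq Cr$, equal to $r^2$ within distance $3r$ of $z$ and supported within distance $4r$. Using a real parameter $s$, put
\[Y=\kk_{\{r^2s\leq t<r^2(s+w(s))\}},\qquad F_1=\int_sY\star\Phi_K^sF_0.\]
The momentum of $s$ is at least $r^2/2$ in $Y$ and equals $-K$ in $\Phi^s_KF_0$. By (S1), $\Lambda(F_1)$ lies above the support of $K$. So $F_1$ is supported over a ball of radius $4r$ in $U$. In the family $\int_NW\star\Phi_K^sF_0$ the momentum of $s$ is identically $-r^2$, so by (S2) this family is $e_{-r^2s}\star A$. Consequently
\[\int_NW\star F_1\cong A\star\kk_{[0,r^2/4)}[-1].\]

Let $T_u$ denote translation of sheaves by $u\in\RR^n$ in our chart, and define
\[\mM(F)=\left(\Phi_f^{-1}F\right)_y\star\kk_{[0,r^2)}.\]
The family $W'\star T_u(W\star F_1)$ is supported over $U$ and in $|u|\leq Cr$. By a change of variables, its integral over $u$ is $W'\star\int_N(W\star F_1)$. Thus
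\begin{equation}\label{product}
\int_u\mM\big(W'\star T_u(W\star F_1)\big)\cong A\star B\star\kk_{[0,r^2/4)}\star\kk_{[0,r^2)}[-1].
\end{equation}

\emph{Step 2: the object \eqref{product} has a $cr^2$-essential level within $Cr^2$ of $a+b$.} By Sard's theorem and (S1), an arbitrarily small change of $p$ and $y$ makes the spectra of $A$ and $B$ finite. By (S3) the new objects are arbitrarily close to the old ones, so it is enough to treat them. By (S4) they are sums of bars, and these have length at most $8r^2$ because $\tau_{8r^2}$ vanishes on both lenses. Hence they contain bars of length at least $\theta r^2/2$ starting within $Cr^2$ of $a$ and $b$ respectively. The convolution $\kk_{[a_0,a_0+l)}\star\kk_{[b_0,b_0+l')}$ has $\kk_{[a_0+b_0,\,a_0+b_0+\min(l,l'))}$ as a summand. Applying this three times proves the assertion.

\emph{Step 3: reduction to one Hamiltonian.} Apply Lemma \ref{ess}(b) to the integral in \eqref{product}, and then Lemma \ref{ess}(a) to the triangles for $W$ and $W'$. We obtain $u$ with $|u|\leq Cr$, and defining functions $b_i$ of $W$ and $b'_k$ of $W'$, such that
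\[\mM\big(e_{b'_k}\star T_u(e_{b_i}\star F_1)\big)\]
has a $cr^2$-essential level within $Cr^2$ of $a+b$. Before doing so we may modify the defining functions away from the supports of the lenses, so that on $U$
\[b_i=-l_z+\gamma,\qquad b'_k=l_z+\gamma'+t_0.\]
Here $|\gamma|,|\gamma'|\leq Cr^2$ and $|d\gamma|,|d\gamma'|\leq Cr$, and $t_0$ is a constant with $|t_0|\leq Cr$.

Up to translation by $t_0$, the object $e_{b'_k}\star T_u(e_{b_i}\star F_1)$ is reached from $F_1$ by applying in turn, for $0\leq s\leq1$, the operations
\[F\mapsto e_{s\gamma}\star F,\qquad F\mapsto e_{l_z}\star T_{su}(e_{-l_z}\star F),\qquad F\mapsto e_{s\gamma'}\star F.\]
At a point $(Q,P)\in T^*U$, the momenta of $s$ are $\gamma(Q)$, $-\langle u,P-p_0\rangle$ and $\gamma'(Q)$ respectively. Throughout, $\Lambda$ stays above a ball of radius $Cr$ about $z$. Cut off the negatives of these three functions outside a ball of twice that radius. By the uniqueness in Theorem \ref{gks}, our three families are generated by the resulting Hamiltonians.

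Now substitute the definition of $F_1$, and apply Lemma \ref{ess} to the integral over $s$ and to the triangle for $Y$. Concatenating four flows, we obtain a Hamiltonian $H_s$, $s\in[0,1]$, supported within distance $Cr$ of $z$ and satisfying
\[|H|\leq Cr^2,\qquad|\nabla H|\leq Cr,\]
such that
\[\mM(\Phi^1_HF_0)\cong\left(\Phi^1_{H\circ f}e_h\right)_y\star\kk_{[0,r^2)}\]
has a $c_0r^2$-essential level within $Cr$ of $a+b$. The constant $c_0>0$ is independent of $j$, $r$ and $z$.

\emph{Step 4: the exponents.} For large $j$ the Hamiltonian $G=H\circ f$ is supported within distance $Cr^\beta$ of $\phi^{-1}(z)$, hence in $T^*U$. We may therefore compute the last object in $\RR^n$, with $h=\langle p,\cdot\rangle$.

Decreasing the exponents while preserving \eqref{exps}, we may assume that $\alpha,\beta<1/2$. Then \eqref{exps} is equivalent to $(1-2\alpha)(1-2\beta)<\alpha\beta$, so we can choose $\vartheta$ with
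\begin{equation}\label{choice}
\frac2\alpha-4<\vartheta<\frac{2\beta}{1-2\beta}.
\end{equation}
Let $m$ be the least positive integer with $2^m\geq r^{-\vartheta}$.

The nonconstant trajectories of $G$ are the images under $f^{-1}$ of curves near $z$ of speed at most $Cr$. For $j$ large in terms of $r$ we may therefore take
\[\ell_k=C(2^{-k}r)^\beta,\qquad1\leq k\leq m.\]
Let $\delta=(c_1r)^{1/\alpha}$. For large $j$, the H\"older bound for $\phi$ shows that $G_s$ oscillates by at most $Cr\delta^\alpha=Cc_1r^2$ on balls of radius $\delta$. Let $G'_s$ be its mollification at scale $\delta$. If the constant $c_1$ is small, then
\[|G-G'|\leq c_0r^2/3,\qquad|\nabla G'|\leq Cr^{2-1/\alpha}.\]
Lemma \ref{dyadic} now gives
\[|a+b-\langle p,y\rangle|\leq C\left(r+r^{\vartheta+4-2/\alpha}+r^{2\beta-\vartheta(1-2\beta)}\right).\]
All the exponents are positive by \eqref{choice}.
\end{proof}

\subsection{Min-max values}
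Let $F=\Phi_fe_0$ and write $F^t$ for its restriction to $N\times\{t\}$. The family joining $e_0$ to $F$ is locally constant where $|t|$ is large. Hence $F^t=\kk_N$ for $t\gg0$ and $F^t=0$ for $t\ll0$. Through the maps $\tau_c$, a class $x\in H^*(N;\mL)$ with local coefficients determines classes $x|_t\in H^*(N;F^t\otimes\mL)$. For $x\neq0$ put
\[c_j(x)=\sup\{t:\ x|_t=0\}.\]
These are the sheaf versions of Viterbo's spectral invariants \cite{Vit}. The next lemma is the usual Lusternik--Schnirelmann argument, compare \cite{BHS3,AI2}.
\begin{lma}\label{gap}
There is $\kappa>0$ such that, for all large $j$, we have $c_j(x\cup x')\geq c_j(x)+\kappa$ whenever $\deg x'>0$ and $x\cup x'\neq0$.
\end{lma}
\begin{proof}
Let $\chi:N\to[0,1]$ be supported in $U$ and equal to $1$ near $Z$. For small $\kappa$ and large $j$, there is no point of $f_j(N)$ above the closure of $\{\chi<1\}$ with $|p|\leq\kappa\max|d\chi|$. By (S1) and (S2),
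\[\int_N\kk_{\{\kappa\chi\leq t<\kappa\}}\star(F\otimes\mL)=0.\]
So $e_{\kappa\chi}\star(F\otimes\mL)\to e_\kappa\star(F\otimes\mL)$ becomes an isomorphism after integration over $N$. If $x|_{t-\kappa}=0$, it follows that $x|_t$ has zero image in $H^*(N;(e_{\kappa\chi}\star F)^t\otimes\mL)$. Therefore $x|_t$ vanishes on the complement of the support of $\chi$. The class $x'$ vanishes on $U$. These two open sets cover $N$, so $(x\cup x')|_t=x|_t\cup x'=0$.
\end{proof}

\begin{lma}\label{carrier}
Let $\theta$ be small. Given $R>0$, for all sufficiently small $r$ and large $j$, each $c_j(x)$ is within $r^2$ of a forward action at some $(z,r)$ with $z\in O$ and $d(z,Z)\leq R$.
\end{lma}
\begin{proof}
Let $S=\int_NF\otimes\mL$ and $\eta=cr^2$, with $c$ small. Consider the triangle
\[S\star\kk_{[0,\eta)}\to S\to e_\eta\star S.\]
If $c_j(x)<t<t'<c_j(x)+\eta$, then $x|_{t'}$ lifts to $(S\star\kk_{[0,\eta)})^{t'}$. The image of this lift at level $t$ is nonzero, as it maps to $x|_t$. So $c_j(x)+\eta/4$ is an $\eta/2$-essential level of $S\star\kk_{[0,\eta)}$.

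Choose a partition of unity $\chi_1+\cdots+\chi_m=1$ on $N$ with $|d\chi_i|\leq C/r$, such that each $\chi_i$ is a sum of nonnegative functions with disjoint supports of diameter less than $r$. One can take $m$ independent of $r$. The partial sums of $\sum_i\eta\chi_i$ filter $\kk_{N\times[0,\eta)}$ in $m$ steps. Each graded piece is a direct sum of sheaves $W=\kk_{\{b_0\leq t<b_1\}}$, supported over sets of diameter less than $r$, with $0\leq b_i\leq r^2$ and $|db_i|\leq r$. The local system is trivial over the support of each $W$. By Lemma \ref{ess}(a), for some $W$ the object $\int_NW\star F$ has an $\eta/2m$-essential level within $\eta$ of $c_j(x)$.

This object has nonempty spectrum, so $f_j(N)$ contains a point above the support of $W$ with $|p|\leq r$. For small $r$ and large $j$, any such point is as close to $Z$ as we please. Hence $W$ is a lens at $(z,r)$ for some $z=\bar z\in N\cap O$ with $d(z,Z)\leq R$. If $\theta\leq c/2m$, the level we found is a forward action, with $h=0$.
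\end{proof}

\subsection{Completion of proof}
\begin{proof}[Proof of Theorem \ref{lag}]
We may assume that $Z$ is finite. Fix a small $R$, then $r=2^{-k}R$ small enough for Lemma \ref{carrier}. Take $j$ large enough for Lemmas \ref{gap} and \ref{carrier}, and for Lemma \ref{compare} at each of the radii $r,2r,\ldots,R$. By Lemma \ref{exist} we can choose a backward action $a(z_0)$ at $(z_0,R)$ for each $z_0\in Z$.

Each $c_j(x)$ is within $r^2$ of a forward action at some $(z,r)$, where $|z-z_0|\leq R$ for some $z_0\in Z$. Compare this with a backward action at $(z,2r)$, that with a forward action at $(z,2r)$, and so on up to a forward action at $(z,R)$. Compare the last with $a(z_0)$. Lemmas \ref{exist} and \ref{compare} give
\[|c_j(x)-a(z_0)|\leq r^2+C\sum_{i\geq0}(2^{-i}R)^\sigma.\]
The constants $C$ and $\kappa$ are independent of $R$, so we may suppose that $R$ was chosen to make the right side less than $\kappa/2$. By Lemma \ref{gap}, the class $1$ and the partial products of a longest nonzero cup product give $\cl(N)+1$ min-max values which differ pairwise by at least $\kappa$. They must correspond to different points of $Z$.
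\end{proof}

To pass to fixed points, let $M$ be as in Theorem \ref{fixed}, with universal cover $\tilde M$. Give $X=(\tilde M\times\tilde M)/\pi_1(M)$ the K\"ahler form $\omega_0=(-\omega)\oplus\omega$ and the complex structure $J_X=(-J)\oplus J$. The diagonal is a Lagrangian $\Delta\cong M$. The following lemma adapts the argument of McDuff \cite{McD}.
\begin{lma}\label{embed}
There is a symplectic embedding $X\to T^*M$ taking $\Delta$ to the zero section.
\end{lma}
\begin{proof}
The function $\rho=d(x,y)^2/2$ is smooth and proper on $X$. Let $\Pi$ be parallel transport from $x$ to $y$. The second variation formula gives $\mathrm{Hess}\,\rho\,(\xi,\xi)\geq|\xi_2-\Pi\xi_1|^2$ for $\xi=(\xi_1,\xi_2)$. Put $\lambda_1=-d\rho\circ J_X$. Since $\Pi$ commutes with $J$,
\[d\lambda_1(\xi,J_X\xi)\geq|\xi_2-\Pi\xi_1|^2+|\xi_2+\Pi\xi_1|^2=2|\xi|^2.\]
Sliding $y$ along the geodesic to $x$ retracts $X$ onto $\Delta$ through uniformly Lipschitz maps. This gives a primitive $\lambda_0$ of $\omega_0$ with $|\lambda_0|\leq C\sqrt\rho$, and $\lambda_1$ satisfies the same bound. The Moser vector field for $(1-s)d\lambda_0+s\,d\lambda_1$ therefore has length at most $C\sqrt\rho$. It is complete and vanishes on $\Delta$, so we may replace $\omega_0$ by $d\lambda_1$.

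The Liouville field of $\lambda_1$ is the gradient of $\rho$ for the K\"ahler metric $d\lambda_1$. It vanishes only on $\Delta$, where its linearisation is the projection onto $J_XT\Delta$. Choose a Weinstein chart near $\Delta$ whose differential sends $J_XT\Delta$ to the cotangent fibres. In this chart $\lambda_1$ differs from the canonical Liouville form by $dh$, where $h$ vanishes to third order on $\Delta$. Subtract from $\lambda_1$ the differential of a cut-off of $h$ supported in a sufficiently thin neighbourhood. The new Liouville field is canonical near $\Delta$, and $\rho$ still increases strictly along it away from $\Delta$. Every point flows backwards into any given neighbourhood of $\Delta$, so the two Liouville flows extend the germ of the chart to the required embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
Let $\phi$ be the uniform limit of Hamiltonian diffeomorphisms $\phi_j$. Lift Hamiltonian isotopies to obtain maps $\tilde\phi_j$ of $\tilde M$ which commute with the deck group. Each has a fixed point, by \cite{Floer}, and hence has one in a given compact fundamental domain. After passing to a subsequence, the $\tilde\phi_j$ therefore converge uniformly to a lift $\tilde\phi$ of $\phi$, and their inverses converge to $\tilde\phi^{-1}$.

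The maps $\id\times\tilde\phi_j$ descend to time-one maps of complete Hamiltonian flows on $X$. Cut off their Hamiltonians outside sufficiently large compact sets, depending on $j$, and use Lemma \ref{embed}. The hypotheses of Theorem \ref{lag} then hold for $\id\times\tilde\phi$, with $N=M$ and $\Omega=\Omega'=X$. Distinct points of $\Delta\cap(\id\times\tilde\phi)(\Delta)$ give distinct fixed points of $\phi$, so $\phi$ has at least $\cl(M)+1$ fixed points.

Finally take $\kk=\mathbb{F}_2$. Every cohomology class of a group in degree $k$ is the image, under a homomorphism of coefficients, of the $k$th power of the Berstein--Schwarz class, which has degree one \cite{DR}. Since $M$ is aspherical, this applies to its top class modulo $2$. Hence the reduction modulo $2$ of the Berstein--Schwarz class has a nonzero power in degree $\dim M$, and $\cl(M)=\dim M$.
\end{proof}

\end{document}
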